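\documentclass[10pt]{amsart}
\usepackage[margin=8em]{geometry}
\usepackage{amssymb,enumitem}
\setlist[enumerate]{label=(\roman*)}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\Ss}{SS}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}

\title{Bi-orbital sheaves and aperiodicity for the classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

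\begin{document}
\begin{abstract}
Lusztig asked for an explicit description of the bi-orbital sheaves on a cyclically graded Lie algebra. We give one for the classical groups. It is a closed condition on Jordan blocks and signs, which replaces the aperiodicity of multisegments. As an application, we determine the Deligne--Langlands--Lusztig parameters of the simple modules of the affine Hecke algebras of types $B$, $C$ and $D$ at every root of unity $q\ne1$.
\end{abstract}
\maketitle

\section*{Introduction}

\subsection*{Bi-orbital sheaves}
Let $G$ be a connected complex reductive group whose Lie algebra $\g$ is cyclically graded. The simple $G_0$-equivariant perverse sheaves on the nilpotent cone of $\g_1$ are indexed by finitely many pairs, each made of an orbit and a local system. Such a sheaf is \emph{bi-orbital} if its Fourier transform is also supported on nilpotent elements. Lusztig \cite[0.6(a)]{Lu11} asked for an explicit description of these sheaves.

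An inner grading of $\mathfrak{gl}_n$ leads to cyclic quivers. The orbits are then multisegments, and the bi-orbital ones are the \emph{aperiodic} ones: in each length, some segment does not occur \cite{Lu92}. For general $G$, Liu \cite[Theorem C]{Liu} proved that the bi-orbital sheaves are the constituents of the complexes induced from bi-orbital supercuspidal sheaves. To know which pairs arise, one still has to decompose these complexes.

\subsection*{Langlands parameters at roots of unity}
The same question is the remaining step in the Deligne--Langlands correspondence at a root of unity $q$. By a theorem announced by Grojnowski \cite{Gr} and proved in \cite[\S7.2]{Liu}, a parameter $(s,z,\chi)$ of Kazhdan and Lusztig \cite{KL} labels a simple module of the affine Hecke algebra exactly when its intersection complex is bi-orbital. In type $A$, aperiodicity turns this into a list. We obtain the list in the other classical types.

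\subsection*{Main results}
A graded classical Lie algebra is built from cyclic quivers and \emph{self-dual} cyclic quivers. A self-dual quiver with $m\ge2$ vertices has two ends, each orthogonal or symplectic, so it has type OO, OS or SS. Its simple sheaves $\IC_\pi$ are indexed by \emph{labels} $\pi=(\m,\eps)$, where $\m$ is a symmetric multisegment and $\eps$ is a collection of signs (\S\ref{labels}). We read the signs at an orthogonal end as the steps of a walk.

Two configurations of segments matter (\S\ref{defs}). A \emph{period} is a chain of $m$ segments which goes once around the cycle. Its members either have the same length, as in type $A$, or follow straight stretches of the walks. A period is \emph{thick} if it uses no segment together with its dual unless that segment is repeated. It is \emph{null} if it follows the stretch along which a walk leaves the origin at full speed. A \emph{section} is a ladder of segments joining the two ends. Its \emph{weight} is the number of these segments plus the absolute heights at which it meets the two walks.

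\begin{theointro}[$=$ Theorem \ref{closed}]
The sheaf $\IC_\pi$ is bi-orbital if and only if the following condition holds.
\begin{itemize}
\item[\rm(SS)] In each length, some segment occurs at most once in $\m$.
\item[\rm(OS)] Every thick period of $\pi$ is null.
\item[\rm(OO)] There is no period, and every section has weight at most $m/2$.
\end{itemize}
\end{theointro}

The proof goes through a second, recursive answer. In \S\ref{bracket} we define operators $e_i$ which shorten labels by a bracket rule. The labels of the supercuspidal sheaves are called \emph{staircases}.

\begin{theointro}[$=$ Theorem \ref{recursive}]
Apply the operators $e_i$ to $\pi$, in any order, until none is defined. Then $\IC_\pi$ is bi-orbital if and only if the result is a staircase whose heights, in type \textup{OO}, add up to at most $m/2$.
\end{theointro}

\begin{theointro}[$=$ Theorem \ref{hecke}]
Let $G$ be a symplectic or spin group and $q\ne1$ a root of unity. The simple modules of its affine Hecke algebra correspond to the Kazhdan--Lusztig parameters whose cyclic components are aperiodic and whose two self-dual components satisfy the condition of Theorem \textup{A}.
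\end{theointro}

We never compute the stalks of $\IC_\pi$. Over a finite field with $Q$ elements, the trace function of $\IC_\pi$ concentrates on its open orbit as $Q\to\infty$. Hence the limit of the isometric part of the induction operator respects bi-orbitality. This limit is elementary, even at a self-dual vertex, and it gives the $e_i$. A microlocal argument and Liu's theorem deal with the labels which cannot be shortened. Theorem A then follows by combinatorics.

We do not treat exceptional types or triality. Nor do we treat sheaves which are equivariant only for a spin group, or only for $\mathrm{SL}_n$ with an inner grading. Such sheaves play no role in Theorem C.

\subsection*{Related works}
For the classical symmetric pairs, the bi-orbital sheaves were found by Vilonen and Xue \cite{VX}. Their supports are related to the Richardson orbits of Trapa \cite{Tr}. The case $m=1$, which we omit, consists of symmetric pairs and ungraded Lie algebras. Cuspidal character sheaves for arbitrary gradings are studied in \cite{LTVX}.

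The bracket rule for cyclic quivers is in \cite{LTV}; see also \cite{AJL}. For $p$-adic classical groups, where $q$ has infinite order, Jantzen \cite{Ja} and Atobe--M\'inguez \cite{AM} computed the derivatives at non-self-dual vertices. Our rule is modelled on theirs, including the sign which defines a linked corner. That sign also governs the characteristic cycles on symmetric matrices \cite{Ra}. Crystals for affine Hecke algebras of type $B$, away from the eigenvalues $\pm1$ and with a different parametrisation, appear in \cite{EK,VV}. The operators of \S\ref{hall} belong to the Hall modules of \cite{Yo}. The shape of Theorem A was suggested by the multipartitions of \cite{FLOTW} and by Greene's invariants \cite{Gre}.

\section*{Convention}
Varieties are complex, except in \S\ref{hall}. A constituent of a complex is a simple constituent of its perverse cohomology. We write $\Ss$ for singular support and $y_+=\max(y,0)$. An interval $[a,b]$ has \emph{length} $b-a+1$ and \emph{midpoint} $(a+b)/2$. It \emph{precedes} $[a',b']$ if $a<a'$ and $b<b'$.

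\section{Reminder on graded classical Lie algebras}

\subsection{Self-dual cyclic quivers}
Fix $m\ge2$, a set $\Gamma\in\{\Z,\frac12+\Z\}$ and signs $\kappa_0,\kappa_1$. The points of $\frac m2\Z$ are called \emph{mirrors}. The reflections in them generate an infinite dihedral group $D$. The mirrors congruent to $jm/2$ modulo $m$ form the \emph{end} $j\in\{0,1\}$. This end is \emph{orthogonal} if $\kappa_j=1$ and \emph{symplectic} otherwise.

Let $V=\bigoplus_{k\in\Gamma}V_k$ have finite-dimensional pieces and two non-degenerate forms $B_0,B_1$. The form $B_j$ is $\kappa_j$-symmetric and pairs $V_k$ with $V_{jm-k}$. Together the forms identify $V_k$ with $V_{k+m}$. Subspaces and maps are understood to be periodic, and dimensions are counted over $\Gamma/m\Z$. Let $K$ be the group of graded automorphisms which preserve both forms. Let $E$ be the space of operators of degree $1$ which are self-adjoint for both. Its dual is the analogous space in degree $-1$.

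The pair $(K^\circ,E)$ equals $(G_0,\g_1)$ for a $\Z/m$-grading of $\mathfrak{so}_n$ or $\mathfrak{sp}_n$, or for an outer $\Z/2m$-grading of $\mathfrak{sl}_n$. Conversely, each grading of these kinds gives a product of such pairs and of cyclic quivers, if triality is excluded \cite[\S7]{Vi}.

\subsection{Labels and walks}\label{labels}
A \emph{segment} is an interval $[a,b]$ with $a\le b$ in $\Gamma$. It stands for a Jordan block with basis in degrees $a,\dots,b$. A \emph{rung} is a segment whose midpoint is a mirror. The nilpotent $K$-orbits in $E$ are classified by their Jordan types \cite{DW}. These are the $D$-invariant multisets $\m$ of segments, of the right graded dimension, in which symplectic rungs have even multiplicity.

The multiplicity space $M_\Delta$ of a rung at the end $j$ carries a non-degenerate $\kappa_j$-symmetric form. The reductive quotient of the stabiliser is the product of the isometry groups of these forms and of general linear groups. So the simple $K$-equivariant perverse sheaves on the nilpotent cone are the $\IC_\pi$, where the \emph{label} $\pi=(\m,\eps)$ includes a $D$-invariant sign $\eps(\Delta)$ for each orthogonal rung in $\m$.

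Every simple $K^\circ$-equivariant sheaf on the nilpotent cone is a summand of some $\IC_\pi$. The summands of $\IC_\pi$ are conjugate under $K$, so each is bi-orbital exactly when $\IC_\pi$ is.

Let $c$ be an orthogonal mirror. List the rungs with midpoint $c$, with multiplicity and by increasing length, as $\Delta_1,\Delta_2,\dots$. The \emph{walk} at $c$ has the \emph{heights}
\[
\eta_0=\begin{cases}0&c\in\Gamma,\\ \frac12&c\notin\Gamma,\end{cases}
\qquad \eta_k=\eta_{k-1}+(-1)^k\eps(\Delta_k).
\]
Thus the copies of one rung give steps of alternating directions.

\subsection{Induction}
Let $\lambda\subset V_i$ be an isotropic line. Isotropy is automatic unless $i$ is a mirror. The stabiliser of $\lambda$ defines parabolic induction $\Ind_i$ from $\lambda^\perp/\lambda$ to $V$, and its left adjoint $\Res_i$.

Call a set of labels, with $V$ varying, \emph{stable} if it contains with $\pi$ the labels of all constituents of $\Ind_i\IC_\pi$ and $\Res_i\IC_\pi$. Both functors preserve nilpotent support and commute with the Fourier transform. Hence the bi-orbital labels form a stable set.

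\subsection{Staircases}
A \emph{staircase} is a label made of orthogonal rungs only, of the following kind. At each orthogonal end $j$ the rungs have lengths $2h_j-1,2h_j-3,\dots$ down to $1$ or $2$, each occurs once, and the walk moves away from $0$ at every step. The \emph{height} $h_j$ is the final absolute height of the walk. A staircase is \emph{admissible} unless the type is OO and $h_0+h_1>m/2$.

\begin{lemm}\label{stair}
\begin{enumerate}
\item A staircase is bi-orbital if and only if it is admissible.
\item Let $\pi$ be bi-orbital and not a staircase. Then there is an $i$ such that $\ker x\cap\ker\xi\cap V_i$ contains an isotropic line for every $(x,\xi)\in\Ss(\IC_\pi)$.
\end{enumerate}
\end{lemm}
\begin{proof}
The cases coming from $\mathfrak{so}_n$ with $n\le2$ are immediate, so let $G$ be semisimple. By \cite[Theorem A]{Liu}, the supercuspidal pairs are those which come from cuspidal pairs of semisimple pseudo-Levi subgroups. Here such a subgroup is a product of two orthogonal or symplectic groups, one for each end. Lusztig's list \cite{Lu84} then shows that the supercuspidal labels are the staircases. For the same reason, a cyclic quiver has a supercuspidal pair only in total dimension $1$.

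By \cite[Theorem C]{Liu}, a bi-orbital sheaf is a constituent of a complex induced from a supercuspidal one. In case (ii) this induction factors through some $\Ind_i$. At each point $(x,\xi)$ of the singular support of an induced complex, $x$ and $\xi$ lie in a common conjugate of the parabolic subalgebra. This proves (ii).

The Fourier transform of a supercuspidal sheaf is a cuspidal character sheaf. It has nilpotent support exactly when $\dim E=\dim K$, by \cite[Introduction, consequences (ii) and (iii) of Theorem A]{LTVX}. For a staircase, put $w(y)=\sum_c(h_c-|y-c|)_+$, summed over the orthogonal mirrors. Then $\dim V_k=w(k)$, and counting matrix entries gives
\[
\dim E-\dim K=\tfrac12\bigl(\kappa_0w(0)+\kappa_1w(\tfrac m2)\bigr)-\tfrac14\int_0^m w'(y)^2\,dy .
\]
Let $\bar h$ be the distance from $h$ to $m\Z$. For $|y-c|\le m/2$, the end of $c$ contributes $(h^2-\bar h^2)/m+(\bar h-|y-c|)_+$ to $w(y)$. So $\dim E-\dim K$ vanishes in types OS and SS. In type OO it equals
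\[
(h_0^2-\bar h_0^2)/m+(h_1^2-\bar h_1^2)/m+(\bar h_0+\bar h_1-m/2)_+ ,
\]
which vanishes exactly when $h_0+h_1\le m/2$.
\end{proof}

\section{The bracket rule}\label{bracket}

\subsection{Blocks}\label{blocks}
Fix $i\in\Gamma$. We divide the segments with right end $i$ or $i-1$ into \emph{blocks}. Each mirror $c<i$ gives a block called a \emph{corner}. With $a=2c-i$, it consists of
\[
S=[a,i],\qquad U=[a+1,i],\qquad U'=[a,i-1],\qquad R=[a+1,i-1].
\]
Let $s$, $t$, $t$ and $r$ be their multiplicities. An orthogonal corner is \emph{linked} if $r,s\ge1$ and $\eps(R)\eps(S)=(-1)^{t+1}$.

If $i$ is a mirror, then $S=[i,i]$ forms the \emph{vertex block}. The remaining segments form the \emph{ordinary blocks} $\{[a,i],[a,i-1]\}$, with multiplicities $n_-$ and $n_+$. Segments of different blocks lie in different $D$-orbits.

We order the blocks by increasing left end, so that longer segments come first. If $i$ is not a mirror, the last block contains the empty segment $[i,i-1]$. We give it infinite multiplicity and the sign $+$.

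Each block has a \emph{word} and two \emph{moves}, which are performed $D$-equivariantly.
\[
\begin{array}{c|l|l|l|l}
&\text{block}&\text{word}&\text{move }e&\text{move }f\\ \hline
1&\text{ordinary}&-^{n_-}\,+^{n_+}&[a,i]\mapsto[a,i-1]&[a,i-1]\mapsto[a,i]\\
2&\text{orthogonal, linked}&-^{s-1}\,+^{r-1}&2S\mapsto U+U'&2R\mapsto U+U'\\
3&\text{orthogonal, unlinked, }t>0&-^{s}\,+^{r}&U+U'\mapsto2R&U+U'\mapsto2S\\
4&\text{orthogonal, unlinked, }t=0&-^{s}\,+^{r}&S\mapsto R&R\mapsto S\\
5&\text{symplectic, }t\text{ even}&-^{s}\,+^{r}&2S\mapsto U+U'&2R\mapsto U+U'\\
6&\text{symplectic, }t\text{ odd}&-^{s+1}\,+^{r+1}&U+U'\mapsto2R&U+U'\mapsto2S
\end{array}
\]
A rung which survives a move keeps its sign. A new rung gets the sign which makes the corner linked in row 3, and the sign of the old rung in row 4. The move $e$ turns the last $-$ of the word into $+$, and $f$ is its inverse.

We regard the letters $-$ and $+$ as copies of segments with right end $i$ and $i-1$ respectively. In a corner they are copies of $S$ and $R$, except that the two middle letters in row 6 are copies of $U$ and $U'$.

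The vertex block has the word $-^{(s-1)_+}$ if $i$ is orthogonal and $-^s$ if $i$ is symplectic. Its move $e$ deletes two copies of $S$. One should think of it as an instance of row 2 or row 5 in which $U$ and $U'$ are empty.

\subsection{The operators}
Concatenate the words of all blocks in order. Repeatedly cancel a $+$ against a $-$ which immediately follows it. Two letters cancelled together are \emph{partners}, and the other letters are \emph{unmatched}.

If some $-$ is unmatched, define $e_i\pi$ by applying $e$ in the block of the last unmatched $-$. Otherwise $e_i\pi$ is undefined. Unless that block is the vertex block, $\pi$ is recovered from $e_i\pi$ by applying $f$ at an unmatched $+$. A label is \emph{reduced} if no $e_i\pi$ is defined.

\begin{theo}\label{recursive}
If $e_i\pi$ is defined, then it is bi-orbital exactly when $\pi$ is. A reduced label is bi-orbital exactly when it is an admissible staircase.
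\end{theo}

The first assertion is proved in \S\ref{hall} and the second in \S\ref{micro}.

\section{Induction over a large finite field}\label{hall}

\subsection{Polar parts}
Write $\pol(A)$ for the partial isometry in the polar decomposition of a matrix $A$. The next lemma is a qualitative form of a bound of R.-C. Li \cite{Li}.

\begin{lemm}\label{polar}
Consider sequences of matrices $A,X,Y$ of fixed sizes with $X\to1$ and $Y\to1$. Then $\pol(XAY)-\pol(A)\to0$.
\end{lemm}
\begin{proof}
Passing to $\left(\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\right)$, we may compare Hermitian matrices $A$ and $Z^*AZ$ with $Z\to1$. Let $u$ and $u'$ be unit eigenvectors of these, with eigenvalues $\lambda$ and $\lambda'$. Then $\lambda\langle u,Zu'\rangle=\lambda'\langle Z^{-1}u,u'\rangle$. If $\lambda$ and $\lambda'$ have different signs in $\{-,0,+\}$, then $|\lambda-\lambda'|=|\lambda|+|\lambda'|\ne0$, so $\langle u,u'\rangle\to0$.
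\end{proof}

In particular, suppose that the columns of $A$, divided by their norms, converge to an orthonormal family. Then this limit is also the limit of $\pol(A)$. The same holds for rows.

\subsection{Trace functions}
Let $Q=v^2$ run through the even powers of a large prime. Consider the functions on isomorphism classes of nilpotent pairs $(V,x)$ over $\mathbb F_Q$, with squared norm $\sum|\varphi(x)|^2/|\Aut x|$. Let $\delta_x$ be the indicator function of $x$, scaled to norm $1$.

The classes of Jordan type $\m$ are indexed by the discriminants $d_\Delta\in\{\pm1\}$ of the quadratic spaces $M_\Delta$. Let $u_\pi$ be the unit vector proportional to
\[
\sum_{x\text{ of type }\m}\ \prod_{\eps(\Delta)=-1}d_\Delta(x)\ \delta_x ,
\]
where rungs are taken modulo $D$. The $u_\pi$ form an orthonormal basis.

Let $O$ be the orbit of $\pi$. On a smaller orbit $O'$ the trace function of $\IC_\pi$ is $O(v^{\dim O-\dim O'-1})$, by the support condition and Deligne's bound on weights. So this function, scaled to norm $1$, tends to $u_\pi$.

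On trace functions, $\Ind_i$ and $\Res_i$ act as multiples of $F$ and of its adjoint $F^*$, where
\[
(F\varphi)(V,x)=\sum_\lambda\varphi(\lambda^\perp/\lambda,x)
\]
and $\lambda$ runs over the isotropic lines of $\ker x\cap V_i$. We may rescale $F$ separately in each graded dimension.

\begin{prop}\label{limit}
The matrix of $\pol(F)$ in the basis $(u_\pi)$ converges as $Q\to\infty$. The coefficient of $u_\pi$ in the limit of $\pol(F)u_{\pi'}$ is non-zero exactly when $\pi'=e_i\pi$.
\end{prop}

\begin{coro}\label{stable}
If $e_i\pi$ is defined, a stable set contains either both or neither of $\pi$ and $e_i\pi$.
\end{coro}
\begin{proof}
Only two graded dimensions are involved. In large characteristic, the constituents of $\Ind_i$ and $\Res_i$ between them are the same as over $\C$ \cite[\S6]{BBD}. Let $P$ be the orthogonal projection onto the span of the trace functions with labels in the stable set. It commutes with $F$ and $F^*$, hence with $\pol(F)$. Its limit is the coordinate projection onto the stable set.
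\end{proof}

The rest of this section proves Proposition \ref{limit}.

\subsection{Factorisation into blocks}
Let $x$ act on $V$ and $x'$ on the smaller space $V'$. Let $n(x,x')$ be the number of lines $\lambda$ which lead from $x$ to $x'$. Let $p(x',x)$ be the probability that a random extension of $x'$ to $\lambda\oplus V'\oplus\lambda^*$ is isomorphic to $x$. Up to a constant, $F^*$ is the average over these extensions. So after rescaling, the entries of $F$ in the basis $(\delta_x)$ are $\sqrt{n(x,x')\,p(x',x)}$.

The space $\ker x\cap V_i$ is filtered by the lengths of the segments. The group $\Aut x$ induces on it every automorphism which is trivial on the associated graded space. Indeed, let $\iota$ embed a segment in a longer one with the same right end. Then $\iota^*$ kills $\ker x$, so $\iota-\iota^*$ is an infinitesimal automorphism which acts there as $\iota$. Hence $\lambda^\perp/\lambda$ depends only on the component of $\lambda$ in the shortest segments on which it is non-zero.

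An extension of $x'$ is given by a linear form on $V'_{i-1}$. Up to isomorphism it depends only on the restriction of this form to $\ker x'$. By the preceding paragraph, it depends only on the longest segments on which that restriction is non-zero. If $i-\frac12$ is an orthogonal mirror, there is also a scalar $\lambda^*\to\lambda$. A change of splitting removes this scalar unless the restriction is zero.

Let the \emph{degree} $\omega_\beta$ of a block $\beta$ be the number of its segments with right end $i$ minus the number with right end $i-1$. A line which changes $\beta$ has arbitrary components in the earlier blocks. A linear form which changes $\beta$ vanishes on them. Therefore
\begin{equation}\label{coproduct}
F=\sum_\beta v^{\sum_{\beta'<\beta}\omega_{\beta'}}F_\beta ,
\end{equation}
where $F_\beta$ involves only the block $\beta$.

The $F_\beta$ are as follows. For an ordinary block with $N=n_-+n_+$, consider the subspaces $L$ of dimension $k=n_-$ in $\mathbb F_Q^N$, up to $\mathrm{GL}_N$. For a corner, consider the subspaces $L$ of dimension $k=s+t$ in a quadratic or symplectic space of dimension $N=r+s+2t$, up to isometry. Here $t=\dim(L\cap L^\perp)$, and $M_S$ and $M_R$ are the non-degenerate quotients of $L$ and $L^\perp$.

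Lines in $M_S\oplus M_U$ correspond to hyperplanes of $L$, with the same effect. A line outside $M_S$ gives $U+U'\mapsto2R$. An isotropic line of $M_S$ gives $2S\mapsto U+U'$. A non-isotropic line is transferred from $M_S$ to $M_R$. In the same way, non-zero linear forms up to scalars correspond to the subspaces which contain $L$ as a hyperplane. Thus
\[
F_\beta=\bigl((Q-1)Q^{k-N}\bigr)^{1/2}\,\partial ,
\]
where $\partial$ sends a function on $k$-dimensional subspaces to its sum over hyperplanes.

The elementary identity $\partial^*\partial-\partial\partial^*=(Q^{N-k}-Q^k)/(Q-1)$ gives
\begin{equation}\label{relation}
F_\beta^*F_\beta-Q\,F_\beta F_\beta^*=1-Q^{\omega_\beta}.
\end{equation}
This relation is preserved by the tensor product \eqref{coproduct}. A space on which it holds is an orthogonal sum of \emph{strings}. A string has orthonormal vectors $w_{a,b}$ of degree $a-b$, with $a+b$ fixed, and
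\[
Fw_{a,b}=\Bigl(\frac{(Q^{a+1}-1)(1-Q^{-b})}{Q-1}\Bigr)^{1/2}w_{a+1,b-1}.
\]
For $b>0$ the coefficient is $v^a(1+o(1))$.

\subsection{Corners}
\begin{lemm}\label{corner}
Let $\beta$ be a block other than the vertex block. In the limit, $\pol(F_\beta)$ sends $u_\pi$ to $u_{f\pi}$ if the word of $\beta$ contains a $+$, and to $0$ otherwise.
\end{lemm}
\begin{proof}
This is clear for ordinary blocks. Take a corner with $r$ finite, fix $k$, and put $A=v^{1-N}\partial$. By the formula for strings, each non-zero singular value of $A$ is asymptotic to a power of $v$.

Define the \emph{depth} $j$ of a label as $t+1$ in row 2, as $t$ in rows 3--5, and as $t-1$ in row 6. The word is then $-^{k-j}\,+^{N-k-j}$. Let $A_0$ be obtained from $A$ by multiplying each entry between depths $j$ and $j'$ by $v^{(j+j')/2}$.

Suppose the corner is orthogonal. A quadratic space of dimension $n$ has $Q^{n-2}$ isotropic lines and $Q^{n-1}/2$ lines of each non-zero square class, up to factors $1+O(Q^{-1})$. The exceptions are that there is only one line if $n=1$, and that there are two isotropic lines or none if $n=2$. In the basis $(u_\pi)$ the entries of $A$ are therefore as follows.
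\begin{itemize}
\item Between labels with parameters $t-1$ and $t$, the entry is $v^{-t}(1+o(1))$ if their signs agree wherever both are defined. Otherwise it is $O(v^{-t-2})$.
\item Between labels with the same $t$, the entry is $O(v^{-2t})$. For $t=0$ it is $1+o(1)$ between unlinked labels of the same sign, and $O(v^{-2})$ otherwise.
\end{itemize}
So $A_0$ is bounded, and we may pass to a convergent subsequence. In the limit, an unlinked label has no entry towards a smaller depth. The diagonal block of depth $0$ is the identity.

A depth $j\ge1$ which occurs on both sides has two linked and two unlinked labels on each side. List the linked ones first. Its diagonal block is then $\left(\begin{smallmatrix}*&1\\1&0\end{smallmatrix}\right)$, where the two identity matrices pair $\pi$ with $f\pi$. At most one depth, the largest, occurs on one side only.

Perform block Gaussian elimination on $A_0$ by increasing depth. In the limit this changes only entries between linked labels. So the pivots $\Sigma_j$ keep the above form, and they are invertible. After undoing the scaling we get
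\[
A=X\Bigl(\bigoplus_j v^{-j}\Sigma_j\Bigr)Y,\qquad X,Y\to1 ,
\]
where the middle matrix is padded with zeros. Our knowledge of the singular values of $A$ forces $\lim\Sigma_j$ to be unitary, so its entry $*$ vanishes. Lemma \ref{polar} now gives the claim.

In a symplectic corner the only entries are $v^{1-t}(1+o(1))$, between $t-1$ and $t$. Each side has at most one label of each depth, and a label with $t$ odd has no entry towards a smaller depth. The same elimination gives pivots which tend to $1$.

Finally let $R$ be empty. Replace $M_R$ by a space of large finite dimension $r$, and fix the total discriminant. In the orthogonal case the norm of a random vector of $M_R$ plays the role of the scalar $\lambda^*\to\lambda$. It is equidistributed up to $O(Q^{-r/2})$. So $F_\beta$ changes by $o(1)$. Since its singular values are bounded below, Lemma \ref{polar} applies. The labels with $\eps(R)=+$ give the functions $u_\pi$. Letting $r\to\infty$ also shows that this block is a sum of strings with $b=\infty$.
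\end{proof}

\subsection{Proof of Proposition \ref{limit}}
By Lemma \ref{corner}, the strings of a block can be chosen so that their vectors $w_{a,b}$ converge to the $u_\pi$ with word $-^a\,+^b$.

The next step is Kashiwara's tensor product rule \cite{Ka}, which we recall in this setting. On $w_{a,b}\otimes w_{a',b'}$, the operator \eqref{coproduct} moves the first factor with coefficient asymptotic to $v^a$. It moves the second with coefficient asymptotic to $v^{a-b+a'}$. For two given strings and a given graded dimension, $b-a'$ is constant. If $b>a'$, the first coefficient dominates each column. If $b\le a'$, the second dominates each row. By Lemma \ref{polar} and induction on the number of blocks, $\lim\pol(F)$ applies $f$ at the first unmatched $+$. This proves the proposition when $i$ is not a mirror.

If $i$ is a mirror, it remains to tensor with the vertex block. Put $\gamma=0$ if $i$ is orthogonal and $\gamma=1$ otherwise. The operator $F_\beta$ counts the isotropic lines in dimension $s+2$. Its leading term has order $v^{s+\gamma}$. It preserves $\eps(S)$ if $s>0$, and produces both signs if $s=\gamma=0$.

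Take a source made of $w_{a,b}$ and $s$ copies of $S$. The two terms of $F$ have orders $v^a$ (if $b>0$) and $v^\nu$, where $\nu=a-b+s+\gamma$. For a given string and graded dimension, $\nu$ is constant. Index the targets by their value of $a$. The normalised column has a limit supported on $a+1$ if $a>\nu$, and on $a$ if $a<\nu$ or $b=0$. In the remaining case $a=\nu$, $b>0$, it is supported on both.

These limits have disjoint supports, so they form $\lim\pol(F)$. Hence a target with parameters $(a,b,s)$ comes from $(a,b,s-2)$ if $b\le s+\gamma-2$. Otherwise it comes from $(a-1,b+1,s)$, provided $a>0$. This is the definition of $e_i$. \qed

\section{A microlocal obstruction}\label{micro}

\subsection{A point of the singular support}
\begin{lemm}\label{covector}
If $e_i\pi$ is undefined, there is $(x,\xi)\in\Ss(\IC_\pi)$ such that $\ker x\cap\ker\xi\cap V_i$ contains no isotropic line.
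\end{lemm}
\begin{proof}
In each linked corner, replace one copy of $R+S$ by $U+U'$. Let $x$ have the resulting Jordan type. We first show that $\Ss(\IC_\pi)$ contains the whole conormal space to the orbit at $x$.

In each modified corner $M_U$ has dimension $t+1$. The graded Slodowy slice at $x$ contains the variety $Y$ of elements $x+\sum c_\beta$, where $c_\beta\colon M_{U'}\to M_U$ is symmetric of rank at most $1$. Let $Y^\circ\subset Y$ be the part where no $c_\beta$ vanishes. It lies in the orbit $O$ of $\pi$.

The set $Y^\circ$ is a connected component of the intersection of $O$ with the slice. To see this, forget the forms. The sequence $0\to U\to S\oplus R\to U'\to0$ is almost split, so each modified corner contributes $2t+1$ to the codimension of the orbit of $x$ in the larger orbit. This is the dimension of the variety of square matrices of size $t+1$ and rank $1$. The claim thus holds for the cyclic quiver, and we take self-adjoint parts.

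So the restriction of $\IC_\pi$ to the slice has an intersection complex of $Y$ as a summand, up to shift. Now $Y=\prod_\beta\C^{t+1}/\{\pm1\}$. The element $-1$ acts on the local system through its action on $S\oplus R$, that is, by $\eps(R)\eps(S)=(-1)^{t+1}$. The intersection complex is therefore the corresponding isotypic part of the direct image of the constant sheaf on $\prod\C^{t+1}$.

A generic linear form pulls back to a non-degenerate quadratic form on each $\C^{t+1}$. Its vanishing cycle is a sphere of dimension $t$, on which $-1$ has degree $(-1)^{t+1}$. So the vanishing cycles of our summand are non-zero. This proves the assertion on the conormal space.

A conormal vector is a self-adjoint operator $\xi$ of degree $-1$ which commutes with $x$. We build one as a sum. In each corner, take a symmetric or alternating map $M_U\to M_{U'}$ of maximal rank. In row 6, let its kernel and a complement of its image be the two middle letters. For each pair of partners $[a',i-1]$ and $[a,i]$ we have $a'<a$. Take an embedding $\iota$ of degree $-1$ of the second into the first, and add $\iota+\iota^*$.

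The adjoint $\iota^*$ vanishes on $\ker x\cap V_i$. Otherwise the two segments would be the $U'$ and $U$ of one corner, whereas partners lie in different blocks. Every $-$ has a partner. So the kernel of $\xi$ on $\ker x\cap V_i$ is zero, or it is the one copy of $[i,i]$ in an orthogonal vertex block which gives no letter. We may choose this copy to be non-isotropic.
\end{proof}

\subsection{Proof of Theorem \ref{recursive}}
The first assertion is Corollary \ref{stable}. By Lemmas \ref{covector} and \ref{stair}(ii), a reduced bi-orbital label is a staircase. Lemma \ref{stair}(i) concludes. \qed

\section{Periods and sections}

\subsection{Main theorem}\label{defs}
Let $c$ be an orthogonal mirror. A segment is \emph{central} at $c$ if its midpoint is $c$ or $c\pm\frac12$. Central segments have \emph{colours}, which are pairs $(\sigma,\alpha)$ with $\sigma=\pm1$ and $\alpha\ge0$.
\begin{itemize}
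\item Suppose a copy of a rung of length $\ell$ moves the walk from $\eta$ to $\eta+\sigma$. It has the colour $(\sigma,\frac{\ell-1}2-\sigma\eta)$. A rung has the colours of all its copies.
\item Any other central segment, of length $\ell$, has the two colours $(\sigma,\frac\ell2-\sigma\eta)$. Here $\eta$ is the height reached after the rungs of length less than $\ell$.
\end{itemize}
A colour is \emph{null} if $\alpha=0$. To picture colours, let a rung of length $\ell$ occupy the time interval from $\frac{\ell-1}2$ to $\frac{\ell+1}2$. A colour is then a line of slope $\sigma$ in the plane of time and height, and the null lines pass through the origin.

Let $\Delta$ and $\Delta'$ have right ends $k$ and $k-1$. There is an \emph{ordinary arrow} $\Delta\to\Delta'$ if $\Delta'$ is at least as long as $\Delta$. There is a \emph{special arrow} if $(\Delta,\Delta')$ is one of the pairs $(S,R)$, $(S,U')$, $(U,R)$ of an orthogonal corner and the two segments share a colour. This colour is unique. It is that of the first copy of $S$, or of the last copy of $R$, for each of these rungs which is involved.

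\begin{defi}
A \emph{period} of $\pi$ is a family $(\Delta_k)_{k\in\Gamma}$ of segments of $\m$ such that
\begin{itemize}
\item $\Delta_k$ has right end $k$, and $\Delta_{k+m}=\Delta_k+m$;
\item there is an arrow $\Delta_k\to\Delta_{k-1}$ for every $k$;
\item the special arrows at any one mirror have the same colour.
\end{itemize}
It is \emph{thick} if every member which is not a rung, and which has a reflection among the members, occurs at least twice in $\m$. It is \emph{null} if it has a special arrow of null colour, or contains a rung of multiplicity one and null colour.
\end{defi}

Midpoints weakly decrease along arrows. So the central members at a mirror are consecutive, and they share a colour. If there is no special arrow, all members have the same length. If two members are exchanged by the reflection in a symplectic mirror and no orthogonal mirror separates them, then all members between them have their length.

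Let $I$ be an interval of integral length $\ell\ge0$ whose midpoint is an orthogonal mirror. Its ends need not lie in $\Gamma$. Let $\mu(I)$ be the largest absolute height which the walk has after all the rungs shorter than $I$ and any number of the rungs of length $\ell$.

\begin{defi}
In type OO, a \emph{section} is a sequence $I,\Delta_1,\dots,\Delta_n,I'$ in which each term precedes the next. Here $n\ge0$, the $\Delta_k$ are segments of $\m$, and the \emph{terminals} $I,I'$ are intervals as above at two consecutive mirrors. Its \emph{weight} is $\mu(I)+n+\mu(I')$. It is \emph{heavy} if its weight exceeds $m/2$.
\end{defi}

In types SS and OS, call $\pi$ \emph{aperiodic} if every thick period is null. In type SS this is the condition of Theorem A. In type OO, call $\pi$ aperiodic if it has no period and no heavy section.

\begin{theo}\label{closed}
The sheaf $\IC_\pi$ is bi-orbital if and only if $\pi$ is aperiodic.
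\end{theo}

By Theorem \ref{recursive}, it suffices to prove two statements.

\begin{prop}\label{invariance}
If $e_i\pi$ is defined, then it is aperiodic exactly when $\pi$ is.
\end{prop}

\begin{prop}\label{reduced}
A reduced label is aperiodic exactly when it is an admissible staircase.
\end{prop}

\begin{exam}
Let $m=3$ and $\Gamma=\frac12+\Z$, with $0$ orthogonal and $\frac32$ symplectic. Let $\m$ consist of $S=[-\frac12,\frac12]$, $U=[\frac12,\frac12]$, $U'=[-\frac12,-\frac12]$, two copies of $[-\frac32,-\frac32]$, and their translates. This is an orbit in a graded $\mathfrak{sp}_6$. The only thick period is $S\to U'\to[-\frac32,-\frac32]\to S-3$, and it is null exactly when $\eps(S)=-1$. So the non-trivial local system is bi-orbital and the trivial one is not.
\end{exam}

\subsection{Two facts on sections}
\begin{lemm}\label{short}
In type \textup{OO}, the following hold.
\begin{enumerate}
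\item The weight of a section is at most $m/2$ plus the length of any of its terms. This remains true if empty segments are allowed.
\item If a period has central members at some mirror and they share a null colour, then there is a heavy section.
\end{enumerate}
\end{lemm}
\begin{proof}
(i) Let the mirrors be $c<c'$. The walk moves by at most $1$ in each length. So $\mu(I)\le y+1-c$, where $y$ is the largest element of $\Gamma$ not exceeding the right end of $I$. Write $\Delta_k=[a,b]$. Counting right ends gives $\mu(I)+k-1\le b-c$. Counting left ends gives $\mu(I')+n-k\le c'-a$. Adding these proves the bound for $\Delta_k$. The same count proves it for a terminal.

(ii) We cut the period at every mirror $c$. Suppose it has $\rho\ge1$ rungs with midpoint $c$. As terminal for the part on the left, take the shortest of them. If a special arrow leaves that rung, take instead the interval of length one less. For the part on the right, take the longest rung, or the interval of length one more if a special arrow enters it. If $\rho=0$, some arrow $\Delta_k\to\Delta_{k-1}$ crosses $c$. Then take for both terminals the interval with right end $k-\frac12$.

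The members which are not rungs now form two sections up to translation. At each mirror, the copies of the common colour carry the walk straight through $\rho$ steps. So the two values of $\mu$ add up to at least $\rho$, and the two weights add up to at least $m$.

For a null colour the inequality is strict. Either the straight stretch starts at a non-zero height and moves away from $0$, or it starts with a rung of length $1$. In the second case that rung is a terminal with $\mu=1$.
\end{proof}

\subsection{Effect of a move}
Let $\pi'$ be obtained from $\pi$ by a move $e$ or $f$ in a block $\beta$, at an unmatched letter. We call it the \emph{active} letter. In the next two lemmas, sections and periods of $\pi'$ may use the empty segments of \S\ref{blocks}. We regard empty orthogonal rungs as steps between the heights $\pm\frac12$. A global change of sign of a walk affects nothing.

A move in row 2 or 3 inserts or deletes two consecutive opposite steps. It preserves the \emph{middle height} of the corner, which is reached after the copies of $R$. A move in row 4 reassigns one step from one rung to the other. All other heights and colours are unchanged.

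We write the proofs for $f$. They use neither the initial heights nor the positivity of lengths. For large $N$, the map $[a,b]\mapsto[-a-Nm,-b+Nm]$ reverses the order of lengths, the walks, the arrows and the words. It exchanges $e$ with $f$, $S$ with $R$, and $U$ with $U'$. So the proofs apply to $e$ as well. In the vertex block, $f$ removes nothing, and $e$ is treated as in row 2 or 5.

We use two facts repeatedly.
\begin{itemize}
\item Every $-$ after the active letter has a partner which also comes after the active letter.
\item A segment of $\m$ with right end $i$ which gives no letter is either some $U$, or the single copy of $S$ in a linked corner. In a linked corner, the colour of the first copy of $S$ gives an arrow $S\to U'$ if $t>0$, and an arrow $S\to R$ if $t=0$.
\end{itemize}

\begin{lemm}\label{sections}
In type \textup{OO}, every section of $\pi$ can be changed into a section of $\pi'$ of at least the same weight.
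\end{lemm}
\begin{proof}
Consider a final part of a section. Suppose its first term has right end $i$ or $i-\frac12$, lies beyond $\beta$, and is not a $U$. We claim that it can be replaced by one of the following:
\begin{enumerate}[label=(\alph*)]
\item a final part of the same weight whose first term has right end $i+\frac12$;
\item a final part of larger weight whose first term is a segment in a block after $\beta$, or a remaining copy of the active segment.
\end{enumerate}
If the first term is not the terminal, put a partner of it in front to obtain (b). Otherwise we may take the terminal to be the interval $S$ of a later corner. If $\mu(S)$ is attained after all copies of $S$, increase the length of the terminal by one to obtain (a). If $S$ gives a letter, put its partner in front. In the remaining case the corner is linked, $s=1$, and $\mu(S)=|\eta|$ for the middle height $\eta$. If $t>0$, use $U'$ followed by the interval between $R$ and $S$. If $t=0$, the walk passes straight through $\eta$, so $\mu(R)=|\eta|+1$. This proves the claim.

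Let $\beta$ be ordinary. We may assume that the section contains $[a,i-1]$ and that this segment disappears. If the next term has right end greater than $i$, or in case (a), replace the segment by $[a,i]$. In case (b), delete it.

Let $\beta$ be a corner. After applying an element of $D$, we may assume that the section starts at $R$, at $S$, or at the interval between them. Only in the last case can it contain $U$. Let $J$ be its first later term other than $U$.

Suppose first that both $R$ and $S$ precede $J$. Then every way of starting in the corner is available. In rows 2 and 3 the best one contributes $|\eta|+1$, where $\eta$ is the middle height. In row 4 it contributes the largest absolute height in the corner. The move changes neither quantity.

If $J$ has left end at most $a+1$, start at $S$. The move does not decrease $\mu(S)$.

If $J$ has right end at most $i$, start at $R$. The move preserves $\mu(R)$ unless $R$ disappears. If it does, apply the claim to the part which begins with $J$. Case (a) leads back to the first situation. In case (b), start at the interval of length one less than $R$, which costs at most $1$.
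\end{proof}

\begin{lemm}\label{periods}
Let $(\Delta_k)$ be a period of $\pi$, assumed thick in types \textup{OS} and \textup{SS}. At each orthogonal end, choose a colour shared by its central members. Then $\pi'$ has a period whose special arrows have the chosen colours and whose members are not all empty. In types \textup{OS} and \textup{SS} it is thick, and all its central members have the chosen colour. In type \textup{OO}, the assertion holds for at least one choice of colours.
\end{lemm}
\begin{proof}
We use three replacements.

\emph{Changing one length.} Suppose that $\Delta'$ is shorter than $\Delta_{k-1}$ and that there is an arrow $\Delta_k\to\Delta'$, of the chosen colour if it is special. Then $\Delta'$ can replace $\Delta_{k-1}$. Indeed, the next arrow becomes ordinary, unless $S\to R$ becomes $U\to R$ with the same colour.

In type OS, the new member cannot be the only central one. For then all lengths would be equal, the old arrow into $\Delta_{k-2}$ would be special, and $\Delta_{k-2}$ would be central. So a new central member inherits the chosen colour from a neighbour.

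Symmetrically, $\Delta_k$ can be replaced by a longer segment which has such an arrow to $\Delta_{k-1}$.

\emph{Replacement} (M). Suppose that $\Delta_{i-1}$ is the active segment and that $\Delta_i$ lies in a later block. If $\Delta_i$ gives letters, let $\Delta'$ be the longest of their partners. If not, let $\Delta'$ be the $U'$ of its corner, or the $R$ if $t=0$. Either $\Delta'=\Delta_{i-1}$, or $\Delta'$ is shorter and replaces it.

This creates no failure of thickness. Suppose that $\Delta'$ is not a rung and that a reflection of it is a member. The two bound a run of equal lengths around a symplectic mirror. The run cannot continue from $\Delta'$ to $\Delta_{i-2}$, since the longer segment $\Delta_{i-1}$ had an arrow to $\Delta_{i-2}$. So it contains $\Delta_i$. If $(\Delta_i,\Delta')=(U,U')$, then $t$ is even. Otherwise $\Delta_i$ is repeated and gives two letters. Both partners are then copies of $\Delta'$.

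\emph{Replacement} (N). Let $P$ be the active segment in row 1, 2 or 5, and put $Z=P+1$. The letters of $Z$ come immediately after the word of $\beta$. Suppose that a member $\Delta_k$ is a reflection of $P$ and that the arrow leaving it is ordinary. In row 1 the second condition is automatic.

The move creates a new copy of the segment which has the same right end as $\Delta_k$ and is longer by one. This copy can replace $\Delta_k$ unless $\Delta_{k-1}$ is a reflection of $Z$. Even then it can do so if $Z$ is an orthogonal rung whose last copy has the chosen colour. In particular, (N) is possible whenever $Z$ gives no letter. Since a new copy is used, thickness is preserved.

We now list the cases in which the move damages the period. The rung $S$ of $\beta$ loses neither copies nor colours.

\emph{Row 1, where $P$ occurs once.} If $P$ is a member, (M) removes it. The segment $Z$ gives no letter, because the active letter is unmatched. So (N) removes a reflection of $P$.

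\emph{Row 1 in type \textup{OS} or \textup{SS}, where $P$ occurs twice and both $P$ and a reflection of it are members; or row 5, where $r=2$ and $P=R$ is a member.} One replacement suffices. If (M) gives nothing shorter, the second copy of $P$ is the partner of a copy of $\Delta_i$. If (N) also fails, then $Z$ gives exactly one letter and a reflection of $Z$ is a member. So $Z=\Delta_i$.

By thickness, $Z$ is then an orthogonal rung. Its last copy does not have the chosen colour. So $Z$ has multiplicity two, its corner is linked, and its first copy has the chosen colour. Replace $P$ by the $U'$ or the $R$ of that corner.

\emph{Rows 2 and 4, where $R$ is a member and survives.} The rung $R$ keeps the colour of its first copy, and in row 2 that of its last copy. In row 4 no special arrow enters $R$. So all special arrows survive. If $R$ lies on no special arrow and the type is OS, then all lengths are equal. By thickness $Z$ gives two letters. So two copies of $R$ survive, and $R$ keeps both its colours.

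\emph{Rows 2 and 4, where $R$ is a member and disappears.} The active letter is the only $+$ of $\beta$, so $Z$ gives no letter. If $\Delta_i$ lies in a later block, use (M). Otherwise a special arrow enters $R$. Then we are in row 2 with $r=2$, and the chosen colour is that of the second copy. So the arrow leaving $R$ is ordinary, and we use (N).

\emph{Row 3 with $t=1$.} In $\pi'$ there is an arrow $S\to R$. Its colour is that of any special arrow of $\pi$ within $\beta$, and it is one of the two colours of $U$. Replace $U$ by $S$ and $U'$ by $R$ wherever they occur. If both occur, the type is OO, and we choose the colour of this arrow.

\emph{Row 3 with $t=2$ in type \textup{OS}, where $U$ and $U'$ are members.} The new corner is linked with $t=1$. So the first copy of $S$ and the last copy of $R$ have opposite directions, and they carry the two colours of $U$. Replace $(U,U')$ by $(S,U')$ or by $(U,R)$, according to the chosen colour.

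\emph{Row 6 with $t=1$.} By thickness, at most one of $U$ and $U'$ is a member. Replace $U$ by $S$, or remove $U'$ by (M).
\end{proof}

\begin{proof}[Proof of Proposition \ref{invariance}]
We apply the two lemmas in both directions between $\pi$ and $e_i\pi$. By Lemma \ref{short}(i), a heavy section has no empty term. So the existence of a heavy section is preserved.

In type OO we may now assume that neither label has a heavy section. By Lemma \ref{short}(ii), the colours chosen in Lemma \ref{periods} can then be taken non-null. In type OS, a non-null period admits a non-null choice.

An arrow from a non-empty segment to an empty one is special and has a null colour. So the period given by Lemma \ref{periods} has no empty member. In type OS it is non-null.
\end{proof}

\subsection{Proof of Proposition \ref{reduced}}
All rungs of a staircase have null colours, and its sections have weight at most $h_0+h_1$. Hence an admissible staircase is aperiodic, by Lemma \ref{short}(ii) in type OO. Two long terminals of equal length form a section of weight $h_0+h_1$. So an aperiodic staircase is admissible.

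It remains to show that a reduced aperiodic label $\pi$ is a staircase. Let $n_k$ be the number of segments of $\m$ with right end $k$, and let $P_k$ be the longest of them. Call a \emph{foot} an orthogonal rung of length $1$ or $2$ with multiplicity one and null colour. Since every $-$ has a partner, the table of \S\ref{blocks} gives two facts.
\begin{itemize}
\item[(F1)] There is an arrow $P_k\to P_{k-1}$, unless $P_k$ is a foot and $n_{k-1}=0$. If the arrow is special, then $P_k$ is a rung of multiplicity one.
\item[(F2)] We have $n_k\le n_{k-1}$, unless $\m$ has an orthogonal rung of length $1$ or $2$ with right end $k$. In that case $n_k\le n_{k-1}+1$.
\end{itemize}
In particular, $(P_k)$ is a period if no $n_k$ vanishes.

\emph{Type} SS. We prove a stronger statement. If $\m\ne0$ has at most one unmatched $-$ in total, over all $i$ modulo $m$, then all segments of maximal length occur at least twice.

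Let $a_k$ be the multiplicity of the segment of maximal length with right end $k$. An ascent $a_k>a_{k-1}$ gives at least $a_k-a_{k-1}$ unmatched letters. A pair $U,U'$ of maximal length and odd multiplicity gives one more.

If $(a_k)$ is not constant, it has a single ascent, of size one. It then takes two consecutive values on two symmetric arcs. Each arc is centred at a mirror, where the value must be even. This is absurd, so $(a_k)$ is constant. An odd value would require an unmatched letter at each end. So the value is even, as claimed.

\emph{Type} OS. Let $\m\ne0$ and define $a_k$ as before. An ascent can occur only at an orthogonal rung, and it has size at most one. By symmetry, $a_k$ has a constant value away from that rung. This value is even, as one sees at the symplectic end. If it were positive, there would be a thick non-null period. So the longest segment is an orthogonal rung of multiplicity one, unique up to translation.

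Suppose its colour is not null, and follow the arrows (F1) from it. A foot reached after fewer than $m$ arrows would have the same midpoint. It would then have the same colour, which is impossible. So $(P_k)$ is a non-null period.

This period is thick. Indeed, consider a symmetric run of equal lengths around a symplectic mirror. Its centre is either a rung, or a pair $U,U'$ with $t$ even. For if $t$ were odd, $U$ would have a partner longer than $U'$. If a member of the run below the centre is repeated, the partners of its letters show that the next member of the run is repeated. This contradicts aperiodicity.

So the longest rung has a null colour. Then each shorter rung at that end has odd multiplicity, and its first copy has the same direction. Remove one copy of each of these rungs and of the longest one. Regard the rest, $\m_0$, as a multisegment of type SS.

By the table, $\m_0$ has the same words as $\pi$, except that one $+$ is lost, in the corner whose $R$ is the longest rung. So $\m_0$ has at most one unmatched $-$. If $\m_0\ne0$, the statement proved for type SS gives a thick non-null period of $\pi$. Hence $\m_0=0$ and $\pi$ is a staircase.

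\emph{Type} OO. There is no period, so some $n_k$ vanishes. Call a mirror $c$ \emph{free} if $n_k=0$ for the largest $k\in\Gamma$ below $c$. By (F2) there is a free mirror $c$. Put $c'=c+m/2$.

By (F1) and (F2), the segments with right end in $[c,c')$ have distinct consecutive right ends. They form a staircase of some height $h$ at $c$, followed by $n\ge0$ segments with midpoints in $(c,c')$. From the top rung on, each precedes the next. If the family is non-empty, its last right end is $c+h+n-1$.

Suppose that $c'$ is not free. If $c'\notin\Gamma$, then $h+n=(m+1)/2$, and the terminal $[c',c']$ completes a heavy section. So $c'\in\Gamma$ and $h+n=m/2$. The same terminal shows that the rung $[c',c']$ does not occur. If $n_{c'}>0$, the family extends by one more segment, and the terminal $[c'-\frac12,c'+\frac12]$ completes a heavy section. So $n_{c'}=0$, and by (F2) no right end lies in $[c',c+m)$.

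In either case, the above description holds at $c'$ as well, with some height $h'$. Suppose that $n>0$. The reflection in $c'$ shows that the $n$ segments with midpoints in $(c,c')$ have left ends $c'-h'-n+1,\dots,c'-h'$. The first of them has right end $c+h$, so its length is $h+n+h'-m/2$. This length is positive. Hence these segments and the two top rungs form a heavy section, which is a contradiction. So $n=0$ and $\pi$ is a staircase. \qed

\section{Applications}

\subsection{Affine Hecke algebras at roots of unity}
Let $G$ be $\mathrm{Sp}(W)$ or $\mathrm{Spin}(W)$, and let $q\in\C^\times$ have finite order $m\ge2$. Let $\mathbf K$ be the affine Hecke algebra of $G$ with parameter $q$, as in \cite[\S7.2]{Liu}. Fix a semisimple $s\in G$. Its centraliser $G^s$ is connected. Consider the pairs $(z,\chi)$, where $z\in\g$ is nilpotent with $\operatorname{Ad}_sz=qz$, and $\chi$ is an irreducible representation of the component group of the stabiliser of $z$ in $G^s$.

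Group the eigenvalues of $s$ on $W$ into cosets of $\langle q\rangle$. Two distinct inverse cosets give a cyclic quiver. Two cosets are their own inverses. One is $\{q^k\}$. The other is $\{-q^k\}$ if $m$ is odd, and $\{q^k:k\in\frac12+\Z\}$ if $m$ is even. Each of the two gives a self-dual quiver, in which $V_k$ is the eigenspace with index $k$.

If $W$ is orthogonal, a mirror is orthogonal exactly when it lies in $\Gamma$. If $W$ is symplectic, it is orthogonal exactly when it does not. So the two quivers have type OS when $m$ is odd, and types OO and SS when $m$ is even.

Suppose that $\chi$ is trivial on the kernel of $G\to\mathrm{GL}(W)$. Then $(z,\chi)$ determines a multisegment for each cyclic quiver. An extension of $\chi$ to the groups $K$ determines a label for each self-dual quiver. The conditions below do not depend on the extension.

\begin{theo}\label{hecke}
The simple $\mathbf K$-modules with central character $s$ are in bijection with the $G^s$-conjugacy classes of pairs $(z,\chi)$ such that
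\begin{enumerate}
\item $\chi$ is trivial on the kernel of $G\to\mathrm{GL}(W)$, and every walk ends at a height of absolute value at most $1$;
\item the multisegment of every cyclic quiver is aperiodic;
\item the two labels are aperiodic in the sense of \S\ref{defs}.
\end{enumerate}
The module attached to $(z,\chi)$ is the cosocle of its standard module.
\end{theo}
\begin{proof}
By \cite[\S7.2]{Liu}, the simple modules are the cosocles attached to the pairs which are bi-orbital and for which $\chi$ occurs in the cohomology of $(G/B)^s_z$. The second condition says that the pair lies in the principal block of Lusztig and Yun \cite{LY}; see \cite[\S5.2]{Liu}. It forces $\chi$ to be trivial on the centre.

Both conditions can be tested on each quiver separately. On a cyclic quiver every sheaf is principal, and bi-orbitality is (ii) by \cite{Lu92}. On a self-dual quiver, bi-orbitality is (iii) by Theorem \ref{closed}.

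Parabolic induction preserves the cuspidal support of a block, and distinct blocks are orthogonal. So the principal labels form a stable set. By Corollary \ref{stable}, a bi-orbital label is principal exactly when the staircase to which it reduces is principal. A staircase is supercuspidal, so it is principal exactly when $K^\circ$ is trivial. This means that its heights are at most $1$. Finally, the operators $e_i$ preserve the final absolute height of each walk. This gives (i).
\end{proof}

\begin{exam}
Let $G=\mathrm{Sp}(W)$ and $q=-1$. On the eigenvalues $\pm1$ the type is SS. So in each length, one of the two segments must occur at most once.

On the eigenvalues $\pm\sqrt{-1}$ the type is OO, and $\mu\ge\frac12$ at both ends. The absence of heavy sections says that all segments are rungs with sign $+$. The absence of periods then says that no length occurs at both ends. These labels are therefore the partitions into even parts with a choice of end for each distinct part.
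\end{exam}

\begin{thebibliography}{FLOTW}
\bibitem[AJL]{AJL} S. Ariki, N. Jacon and C. Lecouvey, \emph{The modular branching rule for affine Hecke algebras of type $A$}, Adv. Math. \textbf{228} (2011).
\bibitem[AM]{AM} H. Atobe and A. M\'inguez, \emph{The explicit Zelevinsky--Aubert duality}, Compos. Math. \textbf{159} (2023).
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).
\bibitem[DW]{DW} H. Derksen and J. Weyman, \emph{Generalized quivers associated to reductive groups}, Colloq. Math. \textbf{94} (2002).
\bibitem[EK]{EK} N. Enomoto and M. Kashiwara, \emph{Symmetric crystals and affine Hecke algebras of type $B$}, Proc. Japan Acad. Ser. A \textbf{82} (2006).
\bibitem[FLOTW]{FLOTW} O. Foda, B. Leclerc, M. Okado, J.-Y. Thibon and T. Welsh, \emph{Branching functions of $A^{(1)}_{n-1}$ and Jantzen--Seitz problem for Ariki--Koike algebras}, Adv. Math. \textbf{141} (1999).
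\bibitem[Gre]{Gre} C. Greene, \emph{An extension of Schensted's theorem}, Adv. Math. \textbf{14} (1974).
\bibitem[Gro]{Gr} I. Grojnowski, \emph{Representations of affine Hecke algebras (and affine quantum $\mathrm{GL}_n$) at roots of unity}, Int. Math. Res. Not. (1994).
\bibitem[Ja]{Ja} C. Jantzen, \emph{Duality for classical $p$-adic groups: the half-integral case}, Represent. Theory \textbf{22} (2018).
\bibitem[Ka]{Ka} M. Kashiwara, \emph{Crystalizing the $q$-analogue of universal enveloping algebras}, Comm. Math. Phys. \textbf{133} (1990).
\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, \emph{Proof of the Deligne--Langlands conjecture for Hecke algebras}, Invent. Math. \textbf{87} (1987).
\bibitem[LTV]{LTV} B. Leclerc, J.-Y. Thibon and E. Vasserot, \emph{Zelevinsky's involution at roots of unity}, J. Reine Angew. Math. \textbf{513} (1999).
\bibitem[Li]{Li} R.-C. Li, \emph{Relative perturbation bounds for the unitary polar factor}, BIT \textbf{37} (1997).
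\bibitem[Liu]{Liu} W. Liu, \emph{Bi-orbital sheaves and affine Hecke algebras at roots of unity}, arXiv preprint, first version November 2019.
\bibitem[LTVX]{LTVX} W. Liu, C.-C. Tsai, K. Vilonen and T. Xue, \emph{Cuspidal character sheaves on graded Lie algebras}, arXiv:2409.04030, version of December 2025.
\bibitem[Lu84]{Lu84} G. Lusztig, \emph{Intersection cohomology complexes on a reductive group}, Invent. Math. \textbf{75} (1984).
\bibitem[Lu92]{Lu92} G. Lusztig, \emph{Affine quivers and canonical bases}, Publ. Math. IH\'ES \textbf{76} (1992).
\bibitem[Lu11]{Lu11} G. Lusztig, \emph{Study of antiorbital complexes}, Contemp. Math. \textbf{557} (2011).
\bibitem[LY]{LY} G. Lusztig and Z. Yun, \emph{$\Z/m$-graded Lie algebras and perverse sheaves, I}, Represent. Theory \textbf{21} (2017).
\bibitem[Ra]{Ra} C. Raicu, \emph{Characters of equivariant $\mathcal D$-modules on spaces of matrices}, Compos. Math. \textbf{152} (2016).
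\bibitem[Tr]{Tr} P. Trapa, \emph{Richardson orbits for real classical groups}, J. Algebra \textbf{286} (2005).
\bibitem[VV]{VV} M. Varagnolo and E. Vasserot, \emph{Canonical bases and affine Hecke algebras of type $B$}, Invent. Math. \textbf{185} (2011).
\bibitem[VX]{VX} K. Vilonen and T. Xue, \emph{Character sheaves for classical symmetric pairs}, Represent. Theory \textbf{26} (2022).
\bibitem[Vi]{Vi} E. B. Vinberg, \emph{The Weyl group of a graded Lie algebra}, Math. USSR-Izv. \textbf{10} (1976).
\bibitem[Yo]{Yo} M. B. Young, \emph{The Hall module of an exact category with duality}, J. Algebra \textbf{446} (2016).
\end{thebibliography}
\end{document}
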